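\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{cor}[Theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\supp}{\operatorname{supp}}

\title{Flexibility in Cartan and Engel Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use the Rumin complex to prove a complete $h$-principle for two geometries defined by a generic field of $2$-planes, namely Cartan's $G_2$ geometry in five dimensions and Engel geometry in four. The principle is parametric, relative, and $C^0$-dense. It holds on closed manifolds and needs no looseness or overtwistedness hypothesis. The main ingredient is a form of convex integration in which the fast variable runs over a Heisenberg nilmanifold instead of a circle. As an application, we identify the weak homotopy type of both spaces of structures. In particular, formally homotopic Engel structures are always homotopic through Engel structures.
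\end{abstract}

\section{Introduction}

The split real form of $G_2$ has two flag manifolds of dimension five. Each is the flat model of a parabolic geometry~\cite{CS}, and the curved versions are
\begin{itemize}\itemsep=0pt
\item a contact distribution carrying a field of Legendrean twisted cubics,
\item a field of $2$-planes $D\subset TM$ such that, for any local frame $X$, $Y$ of $D$, the vector fields
\begin{equation}\label{span}
X,\quad Y,\quad [X,Y],\quad [X,[X,Y]],\quad [Y,[X,Y]]
\end{equation}
span $TM$.
\end{itemize}
The first is $G_2$ contact geometry, for which Eastwood and Moy~\cite{EMoy} provide a spinor calculus. The second goes back to Cartan~\cite{C}, and we shall call $D$ a \emph{Cartan distribution}. If the fields (\ref{span}) span the tangent bundle of a four-manifold instead, then $D$ is an \emph{Engel structure}.

The local theory of these geometries is well developed, and one would like to know which of them live on a given closed manifold. A $G_2$ contact structure is a reduction of the structure group of a contact distribution, so its existence is a matter of algebraic topology by the theorem of Borman, Eliashberg, and Murphy~\cite{BEM}. Cartan and Engel distributions are defined by a differential inequality of second order. For the analogous inequality in three dimensions, which defines contact structures, Bennequin~\cite{B} showed that algebraic topology does not determine the homotopy classes of solutions. The purpose of this article is to show that, in dimensions four and five, it does. The precise statement is Theorem~\ref{main}.

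On open manifolds, the homotopy classification is due to Gromov~\cite{G}. On closed four-manifolds, Vogel~\cite{V} constructed Engel structures whenever the manifold is parallelisable, and Casals, P\'erez, del Pino, and Presas~\cite{CPPP} constructed them in every formal class and in families. Classifications were then obtained for two special classes, the \emph{loose} structures~\cite{CPP} and the \emph{overtwisted} ones~\cite{PV}. These works leave open whether Engel geometry has any counterpart of a tight contact structure. In five dimensions, Dave and Haller~\cite{DH} worked out the topological conditions and asked whether they suffice on closed manifolds. An existence theorem, with a classification up to formal homotopy, has been announced by Adachi~\cite{A}; we make no use of it. As far as we know, the classification up to genuine homotopy is new in both dimensions. For distributions of maximal growth and rank at least three, the $h$-principle is due to Mart\'inez-Aguirre~\cite{MA}, who also shows that ampleness, the hypothesis of convex integration, fails in rank two.

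Ordinary convex integration does take care of the first bracket in (\ref{span}), as we recall in Section~\ref{first}. After this, $D$ projects locally onto the contact distribution of the Heisenberg group. If we perturb $D$ along the fibres of the projection, then the second brackets change, to leading order, by the second-order operator in the Rumin complex. This operator is described in Section~\ref{rumin}. In Section~\ref{cell} we find two elements of its range that are pointwise linearly independent on a compact nilmanifold. This is the heart of the matter, and it allows us to correct the second brackets locally in Section~\ref{second}. The passage from local to global occupies Section~\ref{local}, and the consequences for closed manifolds are drawn in Section~\ref{closed}.

Everything in this article is smooth, and manifolds have no boundary. A \emph{family} of objects on $M$ is parametrised by a manifold $P$ and regarded as a single object over $M\times P$. Lie brackets are taken along $M$, and we suppress the parameter from the notation.

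\section{Generic distributions of rank two}\label{generic}

Let $M$ have dimension $4$ or $5$ and let $D\subset TM$ have rank two. The Lie bracket induces a homomorphism
\[\omega_D\colon\Lambda^2D\to TM/D,\qquad X\wedge Y\mapsto[X,Y]\bmod D.\]
We say that $D$ is \emph{nowhere integrable} if $\omega_D$ has no zeros. In this case $E=D+[D,D]$ has rank three and there is a second homomorphism
\[A_D\colon D\otimes\Lambda^2D\to TM/E,\qquad X'\otimes(X\wedge Y)\mapsto[X',[X,Y]]\bmod E.\]
The fields (\ref{span}) span $TM$ precisely when $D$ is nowhere integrable and $A_D$ is surjective. We then call $D$ \emph{generic}.

Forgetting the origin of these homomorphisms, we define a \emph{formal structure} to be a triple $(D,\omega,b)$ consisting of
\begin{itemize}\itemsep=0pt
\item a rank two subbundle $D\subset TM$,
\item a nowhere vanishing homomorphism $\omega\colon\Lambda^2D\to TM/D$, whose image we write as $E/D$,
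\item a surjective homomorphism $b\colon D\otimes\Lambda^2D\to TM/E$.
\end{itemize}
In four dimensions the kernel of $b$ determines a line field in $D$, and we recover the usual notion of a formal Engel structure. A formal structure is \emph{holonomic} on an open set if $\omega=\omega_D$ and $b=A_D$ there. Thus, generic distributions are the same as everywhere holonomic formal structures.

\begin{Theorem}\label{main}
Let $M$ have dimension $4$ or $5$. Suppose that a family of formal structures on $M$ is holonomic outside a compact set $K\subset M\times P$, and let $O$ be a neighbourhood of $K$. Then there is a homotopy of families of formal structures, constant outside a compact subset of $O$, from the given family to a family of generic distributions. Throughout the homotopy, the plane fields may be kept arbitrarily $C^0$-close to the original ones.
\end{Theorem}

The proof consists of three successive homotopies. We shall allow ourselves to enlarge $K$ inside $O$ as we go.

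\section{The first bracket}\label{first}

Recall that an open subset of the $1$-jet space of a fibre bundle is \emph{ample} if the following holds. Fix a $1$-jet and a covector $\xi$, and consider the affine space of jets differing from this one by $\xi\otimes h$, for vertical vectors $h$. Then each component of the intersection of the subset with this affine space has the whole affine space as its convex hull. Gromov's convex integration theorem says that open ample relations satisfy the parametric, relative, and $C^0$-dense $h$-principle (see \cite[Section~2.4]{G} or \cite[Chapter~18]{EM}). The following consequence is standard.

\begin{prop}\label{firstprop}
In proving Theorem~\ref{main}, we may suppose that $\omega=\omega_D$ everywhere.
\end{prop}

\begin{proof}
Consider the relation $\omega_D\neq0$ on $1$-jets of plane fields. Adding $\xi\otimes h$ to a jet, where $h\in\Hom(D,TM/D)$, changes $\omega_D(X\wedge Y)$ by
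\[\xi(X)h(Y)-\xi(Y)h(X).\]
If $\xi|_D=0$, then nothing changes. Otherwise, this expression takes every value in $TM/D$, which has dimension at least two. The relation then meets our affine space in the complement of an affine subspace of codimension at least two. Hence it is ample.

The $1$-jet $j^1D$ may be modified over $K$, by an algebraic choice, so that its bracket is $\omega$. Gromov's theorem now gives a homotopy from $(D,\omega)$ to $(D',\omega_{D'})$, with $C^0$-small change in the plane field and constant outside a compact subset of $O$. Formal structures form a fibre bundle over the space of pairs $(D,\omega)$, so we may carry $b$ along, keeping it fixed wherever the homotopy is constant.
\end{proof}

From now on $D$ is nowhere integrable and we write a formal structure as $(D,b)$. It remains to arrange that $b=A_D$.

\section{The Rumin complex}\label{rumin}

Let $H=\R^3$, with coordinates $(t,v,u)$ and contact form $\theta=du-v\,dt$. The frame dual to $dv$, $dt$, $\theta$ is
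\[\sX=\partial_v,\qquad\sY=\partial_t+v\,\partial_u,\qquad\sZ=\partial_u=[\sX,\sY],\]
and $\sZ$ commutes with $\sX$ and $\sY$. This frame is preserved by the group $\Gamma$ of transformations
\[(t,v,u)\longmapsto(t+k,\,v+l,\,u+lt+m),\qquad k,l,m\in\Z.\]
The quotient $N=\Gamma\backslash H$ is the compact Heisenberg nilmanifold. It has volume one, and its volume form is preserved by $\sX$, $\sY$, and $\sZ$. Since the abelianisation of $\Gamma$ is $\Z^2$, the classes of $dt$ and $dv$ form a basis of $H^1(N,\R)$.

In this frame, the middle operator of the Rumin complex~\cite{R} takes a pair of functions to a pair of functions:
\begin{equation}\label{ruminop}
d^{(2)}(p,q)=(\sX c-\sZ p,\ \sY c-\sZ q),\qquad\text{where}\quad c=\sX q-\sY p.
\end{equation}
We shall call a pair of functions $\sigma=(\sigma_1,\sigma_2)$ on $N$ a \emph{row}, and say that it is \emph{closed} if $\sX\sigma_2=\sY\sigma_1$. Its \emph{mean} is $\int_N\sigma\in\R^2$.

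\begin{lemma}\label{exact}
A row lies in the range of $d^{(2)}$ if and only if it is closed and has mean zero.
\end{lemma}

\begin{proof}
Put $\widetilde\sigma=(\sigma_1dv+\sigma_2dt)\wedge\theta$. Then
\[d\widetilde\sigma=(\sX\sigma_2-\sY\sigma_1)\,dv\wedge dt\wedge\theta.\]
By Poincar\'e duality, $\widetilde\sigma$ is therefore exact if and only if $\sigma$ is closed and has mean zero. On the other hand, evaluate the equation $d(p\,dv+q\,dt+c\,\theta)=\widetilde\sigma$ on the pairs $(\sX,\sY)$, $(\sX,\sZ)$, and $(\sY,\sZ)$. The result is $c=\sX q-\sY p$ and $\sigma=d^{(2)}(p,q)$.
\end{proof}

\section{A zigzag and a lens}\label{cell}

Our aim is to find two closed rows of mean zero that are everywhere linearly independent. We shall write $\det(\sigma,\tau)=\sigma_1\tau_2-\sigma_2\tau_1$.

The involution
\[j(t,v,u)=\big(v,\,t,\,tv-u+\tfrac12\big)\]
normalises $\Gamma$ and so acts on $N$. It preserves volume and interchanges $\sX$ and $\sY$. Consequently, if $\sigma$ is a closed row, then so is
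\[\widehat\sigma=(\sigma_2\circ j,\ \sigma_1\circ j).\]
The line $\{t=u=0\}$ projects to a circle $\ell\subset N$. This circle is disjoint from $j(\ell)$, which is the projection of $\{v=0,\,u=\frac12\}$. Fix a neighbourhood $W$ of $\ell$ with $W\cap j(W)=\varnothing$.

We begin with a Legendrean curve that descends in the $v$-direction without ever pointing straight down.

\begin{lemma}\label{zigzag}
There is an embedded closed Legendrean curve $\gamma$ in $W$ with $\oint_\gamma dt=0$ and $\oint_\gamma dv=-1$, such that $\dot t$ vanishes at exactly two points, at both of which $\dot v>0$.
\end{lemma}

\begin{proof}
For $0<\rho<\frac12$, set
\[t=\rho\sin s,\qquad v=-\frac{s}{2\pi}-\sin s\cos s,\qquad u=\rho\Big(\frac{\cos^3s}{3}-\frac{s\sin s+\cos s}{2\pi}\Big).\]
Then $\dot u=v\dot t$. Increasing $s$ by $2\pi$ replaces $(t,v,u)$ by $(t,v-1,u-t)$, so we obtain a closed Legendrean curve in $N$ with the stated periods. It lies in $W$ if $\rho$ is small. Where $\cos s=0$, we have $\dot v=1-\frac1{2\pi}>0$.

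To see that the curve is embedded, note that
\[u-vt=\rho\cos s\,\Big(\sin^2s+\frac{\cos^2s}{3}-\frac1{2\pi}\Big),\]
where the last factor lies between $0$ and $1$, strictly. Suppose that two points of the curve are related by $\Gamma$. As $|t|<\frac12$, they have the same value of $t$, and so their values of $u-vt$ differ by an integer. As $|u-vt|<\frac12$, these values are equal. Thus both $\sin s$ and the sign of $\cos s$ agree, and the parameters agree modulo $2\pi$.
\end{proof}

The constant row $(1,0)$ represents $dv$, which cannot be positive all along $\gamma$. This can be remedied by a perturbation that hardly changes the first entry.

\begin{lemma}\label{lens}
There is a closed row $\sigma$ of mean zero, supported in $W$, such that $|\sigma_1|<1$ on $N$ and
\begin{equation}\label{transverse}
(1+\sigma_1)\,\dot v+\sigma_2\,\dot t>0\qquad\text{along }\gamma.
\end{equation}
\end{lemma}

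\begin{proof}
We shall take
\[\sigma=d^{(2)}(0,G)=(\sX\sX G,\ \sY\sX G-\sZ G)\]
for a suitable function $G$. The two zeros of $\dot t$ divide $\gamma$ into open arcs $\gamma_\pm$, on which $\pm\dot t>0$. Lifted to $H$, each is a graph $v=v_\pm(t)$, $u=u_\pm(t)$ over $(-\rho,\rho)$. Since $\dot v>0$ near the ends of these arcs, there are compactly supported functions $c_\pm$ on $(-\rho,\rho)$ such that
\[\dot v+c_\pm(t)\,\dot t>0\qquad\text{along }\gamma_\pm.\]
Choose $\psi,\chi\in C_c^\infty(\R)$ with $\psi(x)=x$ and $\chi(x)=1$ near $x=0$, and put
\[G_\pm=-c_\pm(t)\,\varepsilon\,\psi\Big(\frac{u-u_\pm(t)}{\varepsilon}\Big)\,\chi\big(v-v_\pm(t)\big).\]
Let $G$ be the sum of all $\Gamma$-translates of $G_++G_-$.

If $\varepsilon$ and the support of $\chi$ are small, then $G_\pm$ is supported as near as we please to a compact subarc of $\gamma_\pm$. Hence $G$ is supported in $W$. Also, since $\gamma$ is embedded, $G$ agrees with $G_\pm$ near the lift of $\gamma_\pm$ and vanishes near the two zeros of $\dot t$. Now $\sX G_\pm$ vanishes near the lift of $\gamma_\pm$, and $\sZ G_\pm=-c_\pm$ along it. Thus $\sigma=(0,c_\pm)$ along $\gamma_\pm$, which gives (\ref{transverse}). Finally, with $\chi$ fixed, $\sX\sX G=O(\varepsilon)$ uniformly on $N$.
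\end{proof}

Next we smear out $\gamma$ to obtain a row.

\begin{lemma}\label{smear}
There is a closed row $\zeta$ of mean $(0,-1)$, supported in $W$, such that
\[\det\big((1,0)+\sigma,\ \zeta\big)\geq0\qquad\text{on }N.\]
\end{lemma}

\begin{proof}
For every function $f$, the vector field $f\sZ+(\sY f)\sX-(\sX f)\sY$ preserves $\ker\theta$. Finitely many such fields span $TN$ at every point. Composing their flows and applying the result to $\gamma$, we obtain closed Legendrean curves $\gamma_\lambda$, for $\lambda$ near $0$ in some $\R^d$, with $\gamma_0=\gamma$. For small $\lambda$, the map $(\lambda,s)\mapsto\gamma_\lambda(s)$ is a submersion, and $\gamma_\lambda$ lies in $W$ and satisfies (\ref{transverse}).

Let $\phi\geq0$ be a bump function of integral one supported on such $\lambda$. Define $\zeta$ by requiring that
\[\int_N\det(\tau,\zeta)=\int_{\R^d}\phi(\lambda)\oint_{\gamma_\lambda}(\tau_1\,dv+\tau_2\,dt)\ d\lambda\]
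for all rows $\tau$. Its entries are smooth, since a submersion pushes compactly supported smooth densities forward to smooth densities.

Take $\tau=(\sX f,\sY f)$. The curves are Legendrean, so the right hand side vanishes, and integration by parts shows that $\zeta$ is closed. Taking $\tau$ constant gives the mean. Taking $\tau=f\cdot((1,0)+\sigma)$, for arbitrary $f\geq0$, gives the inequality.
\end{proof}

We now treat the two rows of the identity matrix $I$ symmetrically.

\begin{prop}\label{cellprop}
There are $2\times2$ matrices $\kappa$ and $\Theta$ of functions on $N$, all of whose rows lie in the range of $d^{(2)}$, such that, everywhere on $N$,
\begin{itemize}\itemsep=0pt
\item $\det(I+s\kappa)>0$ for $0\leq s\leq1$,
\item $\det(I+\kappa+s\Theta)>0$ for $s\geq0$,
\item $\det\Theta>0$.
\end{itemize}
\end{prop}

\begin{proof}
Put
\[\kappa=\begin{bmatrix}\sigma\\ \widehat\sigma\end{bmatrix},\qquad
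\Xi=\begin{bmatrix}\widehat\zeta\\ \zeta\end{bmatrix},\qquad\Theta=I+\kappa+\Xi.\]
All rows here are closed. The mean of $\kappa$ is zero and that of $\Xi$ is $-I$, so Lemma~\ref{exact} applies to $\kappa$ and $\Theta$.

On $W$, the rows $\widehat\sigma$ and $\widehat\zeta$ vanish. For $0\leq s\leq1$ and $a\geq0$, we therefore have
\[\det(I+s\kappa)=1+s\sigma_1>0\]
and
\[\det(I+\kappa+a\Xi)=1+\sigma_1+a\det\big((1,0)+\sigma,\ \zeta\big)>0.\]
Composing either matrix with $j$ interchanges both its rows and its columns, so the same inequalities hold on $j(W)$. Elsewhere both matrices equal $I$. The first assertion is now proved. The third is the case $a=1$, and the second follows from
\[I+\kappa+s\Theta=(1+s)\Big(I+\kappa+\frac{s}{1+s}\,\Xi\Big).\qedhere\]
\end{proof}

Two comments may help to place this construction. Closed rows are the same as volume-preserving Legendrean vector fields, and Engel structures were built from such fields by Mitsumatsu~\cite{Mi}. Also, the field corresponding to $(1,0)+\sigma$ describes a particle with position $u$ and velocity $v$, moving in a weak but sharply focusing potential. Lemma~\ref{lens} was suggested by the way in which such lenses destroy the invariant circles of a twist map, as in Mather's work~\cite{Ma}.

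\section{The second bracket via the Rumin complex}\label{second}

A \emph{Heisenberg projection} for $D$ on an open set $U\subset M\times P$ is a map $\pi\colon U\to H$ whose derivative along $M$ takes $D$ isomorphically onto $\ker\theta$. Given such a map, let $X$, $Y$ be the frame of $D$ that is $\pi$-related to $\sX$, $\sY$. Then $Z=[X,Y]$ is $\pi$-related to $\sZ$. It follows that the \emph{vertical} bundle $V=TM\cap\ker d\pi$ is a complement to $E$, and that $[X,Z]$ and $[Y,Z]$ are vertical. Using the frame $X$, $Y$, we may regard $A_D$ and $b$ as homomorphisms $\R^2\to V$. The two columns of $A_D$ are then $[X,Z]$ and $[Y,Z]$.

For $\delta>0$, let $\pi_\delta\colon U\to N$ be the composite of $\pi$, the dilation
\[(t,v,u)\longmapsto(t/\delta,\ v/\delta,\ u/\delta^2),\]
and the quotient map. If $S(x,y)$ is any quantity depending on $x\in U$ and $y\in N$, write $S^\delta(x)=S(x,\pi_\delta(x))$. For vertical vector fields $S$ and $S'$ depending on $y$, the chain rule gives
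\begin{equation}\label{chain}
\begin{aligned}
{}[X,S^\delta]&=\delta^{-1}(\sX S)^\delta+[X,S]^\delta,&\qquad
[Y,S^\delta]&=\delta^{-1}(\sY S)^\delta+[Y,S]^\delta,\\
[Z,S^\delta]&=\delta^{-2}(\sZ S)^\delta+[Z,S]^\delta,&
[S^\delta,S'^\delta]&=[S,S']^\delta.
\end{aligned}
\end{equation}
Here $\sX$, $\sY$, $\sZ$ act on $y$, and the brackets on the right are taken with $y$ fixed. Every term is vertical.

Now take two such fields $p$ and $q$, compactly supported in $U\times N$, and let $D_\delta$ be spanned by
\begin{equation}\label{perturb}
X_\delta=X+\delta^2p^\delta\qquad\text{and}\qquad Y_\delta=Y+\delta^2q^\delta.
\end{equation}
These fields are still $\pi$-related to $\sX$ and $\sY$. Hence $D_\delta$ is nowhere integrable and $\pi$ is a Heisenberg projection for it. With $c=\sX q-\sY p$, the formulae (\ref{chain}) give
\[Z_\delta=[X_\delta,Y_\delta]=Z+\delta c^\delta+\delta^2\big([X,q]-[Y,p]\big)^\delta+\delta^4[p,q]^\delta.\]
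Applying them again, we find that
\begin{align*}
[X_\delta,Z_\delta]&=[X,Z]+(\sX c-\sZ p)^\delta+O(\delta),\\
[Y_\delta,Z_\delta]&=[Y,Z]+(\sY c-\sZ q)^\delta+O(\delta),
\end{align*}
where the errors are uniform and are supported with the perturbation. By (\ref{ruminop}), this says that
\begin{equation}\label{key}
A_{D_\delta}=A_D+\big(d^{(2)}(p,q)\big)^\delta+O(\delta).
\end{equation}

\begin{prop}\label{correct}
Let $(D,b)$ be a family of formal structures. Suppose that $D$ has a Heisenberg projection on $U$, and that $b=A_D$ on $U\setminus C$ for some compact $C\subset U$. Then $(D,b)$ is homotopic to a family that is holonomic on $U$. The homotopy is constant outside a compact subset of $U$, and changes the plane fields by an arbitrarily $C^0$-small amount.
\end{prop}

\begin{proof}
Choose a right inverse $b^+\colon V\to\R^2$ of $b$ and put $B=I+b^+(A_D-b)$. This is a $2\times2$ matrix of functions on $U$ such that
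\[A_D=bB\quad\text{on }U,\qquad B=I\quad\text{on }U\setminus C.\]
Choose compactly supported functions $\alpha,\beta\colon U\to[0,1]$ with $\beta=1$ on $C$ and $\alpha=1$ on $\supp\beta$. For a constant $R>0$, define a matrix of functions on $U\times N$ by
\[\Psi=B+\alpha\kappa+R\beta\Theta,\]
and consider the piecewise linear path
\begin{equation}\label{path}
I\ \longrightarrow\ I+\alpha\kappa\ \longrightarrow\ I+\alpha\kappa+R\beta\Theta\ \longrightarrow\ \Psi.
\end{equation}
The first two segments consist of invertible matrices, by the first two assertions of Proposition~\ref{cellprop}. The third is constant except over $C$. There it has the form $R\Theta+O(1)$, and so consists of invertible matrices once $R$ is large. Fix such an $R$. The whole path is constant outside $\supp\alpha$.

By Proposition~\ref{cellprop}, there are $\R^2$-valued functions on $N$ with $d^{(2)}(p_1,q_1)=\kappa$ and $d^{(2)}(p_2,q_2)=\Theta$, the operator being applied row by row. Set
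\[p=b(\alpha p_1+R\beta p_2),\qquad q=b(\alpha q_1+R\beta q_2).\]
Then $d^{(2)}(p,q)=b(\Psi-B)$, and (\ref{key}) becomes
\[A_{D_\delta}=b\Psi^\delta+O(\delta).\]
The values of $b\Psi$ on $\supp\alpha\times N$ form a compact set of surjections. For small $\delta$, the segment from $b\Psi^\delta$ to $A_{D_\delta}$ therefore consists of surjections.

The required homotopy has three stages. First, keep $D$ fixed and use (\ref{path}) to move $b$ to $b\Psi^\delta$. Next, move $D$ to $D_\delta$ by turning on the perturbation (\ref{perturb}) linearly. All intermediate plane fields have $\pi$ as a Heisenberg projection, so we may keep the surjection $b\Psi^\delta\colon\R^2\to V$ as their formal second bracket. Finally, follow the segment to $A_{D_\delta}$. The plane fields change by $O(\delta^2)$.
\end{proof}

\section{Localisation}\label{local}

Heisenberg projections exist near every point, and their domains are stable under perturbation.

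\begin{prop}\label{charts}
Let $D$ be a family of nowhere integrable plane fields. Every point of $M\times P$ has a neighbourhood $U$ such that all families sufficiently $C^1$-close to $D$ have a Heisenberg projection on $U$.
\end{prop}

\begin{proof}
Choose a local frame $X$, $Y$ of $D$ and put $Z=[X,Y]$. Choose a hypersurface in $M$ through the given point, transverse to $X$. Take two functions on it and extend them to functions $t$ and $u$ satisfying $Xt=Xu=0$. Since $X$, $Y$, $Z$ are linearly independent, we can arrange that $Yt=Zu=1$ and $Yu=Zt=0$ at the given point. Hence
\begin{equation}\label{open}
Yt\neq0\qquad\text{and}\qquad Yt\cdot Zu-Yu\cdot Zt\neq0
\end{equation}
on the closure of some small neighbourhood $U$.

A $C^1$-close family has a $C^1$-close frame. Repeating the construction with the same initial data changes $t$ and $u$ by a $C^1$-small amount, and $Z$ by a $C^0$-small amount. Thus (\ref{open}) persists on $U$.

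Whenever (\ref{open}) holds, put $v=Yu/Yt$. Then $du-v\,dt$ annihilates $X$ and $Y$, and
\[Xv=\frac{Yt\cdot Zu-Yu\cdot Zt}{(Yt)^2}\neq0.\]
Together with $Xt=0$ and $Yt\neq0$, this shows that $(t,v,u)$ is a Heisenberg projection.
\end{proof}

We cannot simply apply Proposition~\ref{correct} in one such neighbourhood after another, because the perturbation (\ref{perturb}) is not $C^1$-small. Instead, we first break the non-holonomic set into small disjoint pieces by a perturbation that is $C^1$-small. This is a variant of holonomic approximation~\cite{EM}, with control on lower derivatives as in \cite{AG}. We give a direct proof, starting with a Euclidean model.

\begin{lemma}\label{model}
Write points of $\R^d$ as $(y,z)\in\R\times\R^{d-1}$, and let $\eta>0$. There is a periodic function $\varphi$ on $\R^d$ such that
\[|\operatorname{Hess}\varphi-dy^2|<\eta\]
outside a locally finite union of pairwise disjoint compact boxes of bounded diameter.
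\end{lemma}

\begin{proof}
On $\R$ there is a periodic partition of unity with two terms, each supported in a periodic union of disjoint compact intervals. Taking products, we obtain a periodic partition of unity $\chi_1,\dots,\chi_J$ on $\R^{d-1}$, with each $\chi_i$ supported in a periodic union of disjoint compact cubes.

Choose disjoint compact intervals $I_1,\dots,I_J\subset(0,1)$, and functions $\psi_i$ of period one with $\psi_i''=1$ outside $I_i+\Z$. Put
\[\varphi(y,z)=\sum_i\psi_i(y)\,\chi_i(z/r).\]
Outside the union of the sets $(I_i+\Z)\times r\supp\chi_i$, we have $\varphi_{yy}=1$. All other second derivatives are $O(1/r)$. It suffices to take $r$ large.
\end{proof}

Fix a Riemannian metric on $M\times P$.

\begin{prop}\label{fragment}
Let $(D,b)$ be a family of formal structures that is holonomic outside a compact set $K$, and let $\varepsilon>0$. There is a homotopy, constant outside $K$, to a family $(D',b')$ such that
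\begin{itemize}\itemsep=0pt
\item $D'$ and all intermediate plane fields are arbitrarily $C^1$-close to $D$,
\item $(D',b')$ is holonomic outside finitely many pairwise disjoint compact subsets of $K$, each of diameter less than $\varepsilon$.
\end{itemize}
\end{prop}

\begin{proof}
For a section $g$ of $\Hom(D,D^\perp)$ supported in $K$, let $D_g\subset TM$ be its graph. If $g$ is $C^1$-small, then $D_g$ is nowhere integrable and $E^\perp$ is a complement to $D_g+[D_g,D_g]$. We may then regard all second brackets as homomorphisms $D\otimes\Lambda^2D\to E^\perp$.

The bracket $A_{D_g}$ is affine in the second derivatives of $g$, with coefficients depending smoothly on the $1$-jet of $g$. Hence
\begin{equation}\label{linear}
A_{D_g}=A_D+L(\nabla^2g)+O\big(\|g\|_{C^1}(1+\|g\|_{C^2})\big),
\end{equation}
where $\nabla^2g$ is the Hessian along $M$ for any fixed connection, and $L$ is the bundle map
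\[L(\xi^2\otimes h)\colon\ X'\otimes(X\wedge Y)\longmapsto\xi(X')\big(\xi(X)h(Y)-\xi(Y)h(X)\big)\bmod E.\]
Taking $(\xi(X),\xi(Y))$ to be $(1,0)$ and $(0,1)$ shows that $L$ is surjective.

Quadratic forms are spanned by squares of linear forms. Using a partition of unity, we may therefore write
\[b-A_D=\sum_{k=1}^mL(dy_k^2\otimes h_k).\]
Here each $h_k$ is supported in $K$ and in a product chart $x_k$ on $M\times P$, whose first coordinate $y_k$ is a function on $M$. With $\varphi$ as in Lemma~\ref{model}, put
\[g=\sum_{k=1}^mn_k^{-2}\,\varphi(n_kx_k)\,h_k,\qquad n=\min_kn_k.\]
For fixed $\varphi$, as $n\to\infty$ the norm $\|g\|_{C^2}$ stays bounded and $\|g\|_{C^1}=O(1/n)$.

Let $\Sigma_k$ be the set of points in $\supp h_k$ at which $n_kx_k$ lies in one of the exceptional boxes, and let $\Sigma=\bigcup_k\Sigma_k$. By (\ref{linear}),
\[|A_{D_g}-b|\leq C_0\eta+O(1/n)\qquad\text{outside }\Sigma,\]
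where $C_0$ does not depend on $\varphi$. We first choose $\eta$ small, and then require $n$ to be large, so that the segment from $b$ to $A_{D_g}$ consists of surjections outside $\Sigma$.

Each $\Sigma_k$ is a finite disjoint union of compact pieces of diameter $O(1/n_k)$. We now choose the $n_k$ successively. Suppose that $\Sigma_1\cup\dots\cup\Sigma_{k-1}$ is a finite disjoint union of compact sets of diameter less than $\varepsilon$. If $n_k$ is large enough, then no piece of $\Sigma_k$ meets two of these sets. Moreover, adjoining to each set the pieces that meet it keeps its diameter below $\varepsilon$. By induction, $\Sigma$ is a finite disjoint union of compact sets of diameter less than $\varepsilon$.

Enlarge these sets to disjoint compact neighbourhoods, still of diameter less than $\varepsilon$. Choose a function $\mu$ with values in $[0,1]$, supported in their union and equal to one near $\Sigma$. Put
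\[D'=D_g,\qquad b'=\mu b+(1-\mu)A_{D_g}.\]
The homotopy is obtained by first turning on $g$ linearly, with $b$ fixed, and then following the segment from $b$ to $b'$. The family $(D',b')$ is holonomic outside $K\cap\supp\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{firstprop}, we may suppose that $D$ is nowhere integrable and that $b=A_D$ outside a compact set $K\subset O$. Cover $K$ by finitely many neighbourhoods from Proposition~\ref{charts}. Choose $\varepsilon$ so that every subset of $K$ of diameter less than $\varepsilon$ lies in one of them.

Apply Proposition~\ref{fragment}, with $D'$ so $C^1$-close to $D$ that it has a Heisenberg projection on each of these neighbourhoods. The remaining non-holonomic pieces have pairwise disjoint open neighbourhoods in $O$, each carrying a Heisenberg projection for $D'$. Apply Proposition~\ref{correct} in each of them. The result is holonomic everywhere. All three homotopies are constant outside a compact subset of $O$, and change the plane fields by an arbitrarily $C^0$-small amount.
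\end{proof}

\section{Closed manifolds}\label{closed}

On a closed manifold, we give spaces of sections the $C^\infty$ topology.

\begin{cor}\label{weak}
On a closed manifold of dimension $4$ or $5$, the inclusion of the space of generic distributions into the space of formal structures is a weak homotopy equivalence.
\end{cor}

\begin{proof}
Consider a family of formal structures parametrised by the unit ball in $\R^k$ and holonomic over its boundary. Genericity is an open condition, so after a homotopy of such families we may suppose that ours is smooth, is defined over $P=\R^k$, and is holonomic outside the ball of radius $\frac12$. Theorem~\ref{main} deforms it, relative to the unit sphere, to a holonomic family. Hence all relative homotopy sets are trivial.
\end{proof}

In particular, two Engel structures on a closed manifold are homotopic through Engel structures if and only if they are formally homotopic. By the existence results of \cite{CPP,PV}, each is therefore homotopic to a loose one and to an overtwisted one. Up to homotopy, there are no tight Engel structures.

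In five dimensions, a formal structure on a given plane field amounts to an isomorphism of vector bundles, and we obtain the following.

\begin{cor}
A field of $2$-planes $D$ on a closed five-manifold can be $C^0$-approximated by Cartan distributions if and only if
\[TM/D\cong\Lambda^2D\oplus\big(D\otimes\Lambda^2D\big).\]
Two Cartan distributions are homotopic through Cartan distributions if and only if they are formally homotopic.
\end{cor}

\begin{proof}
Such an isomorphism provides $\omega$ and $b$, so Theorem~\ref{main} applies. Conversely, the brackets of a Cartan distribution give such an isomorphism, and its existence is unaffected by a $C^0$-small change of plane field. The last assertion is part of Corollary~\ref{weak}.
\end{proof}

For orientable $D$, this condition is expressed in terms of characteristic classes in~\cite{DH}. Each oriented Cartan distribution determines a split signature conformal structure~\cite{N} with a twistor spinor~\cite{HS}, so the corollary also supplies these on closed manifolds. The statement is simplest when $D$ is trivialised.

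\begin{cor}
Let $M$ be a closed five-manifold. Sending $(X,Y)$ to the fields \textup{(\ref{span})} is a weak homotopy equivalence from the space of pairs of vector fields for which these form a frame to the space of all frames of $TM$.
\end{cor}

\begin{proof}
A frame of $D$ can be carried along any homotopy of plane fields, and kept fixed wherever the homotopy is constant. Hence Corollary~\ref{weak} remains true when both kinds of structure are equipped with a frame of $D$. A formal structure so equipped consists of $X$ and $Y$, a third vector field modulo $D$, and two more modulo $E$, subject to linear independence. The space of frames of $TM$ maps to the space of such data with affine fibres, and this map is a homotopy equivalence.
\end{proof}

Finally, it is worth noting where the dimension was used. In three dimensions $TM/D$ is a line bundle and Proposition~\ref{firstprop} fails, as Bennequin's theorem requires. In six or more dimensions, a rank two distribution of maximal growth involves longer brackets than those in (\ref{span}), and we have not treated these.

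\end{document}
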